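\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{construction}{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\renewcommand{\c}{\mathbf{c}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
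\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Rates of Fourier decay for Gibbs measures of the Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast the Fourier transform of a Gibbs measure $\mu$ for the Gauss map tends to zero. For a Lipschitz potential with a light tail and correlation dimension $D>1/2$ we prove that
$$|\widehat\mu(\xi)|=O(|\xi|^{-\eta})\quad\text{for every }\eta<\frac{2D-1}{5}.$$
A version with $L^p$ dimensions covers all the measures in the theorem of Jordan and Sahlsten. It follows that the badly approximable numbers have Fourier dimension at least $2/5$, and that the Fourier--Stieltjes transform of Minkowski's question mark function is $O(|\xi|^{-0.137})$. We then disprove the natural guess that the true exponent is always $D/2$. No measure on the continued fractions with even digits decays faster than $|\xi|^{-1/4}$, and the same holds on certain continued fraction Cantor sets of dimension arbitrarily close to $1$. The proofs rest on a two-dimensional large sieve for continuants and on a positivity property of Jacobi's theta function.
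\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Fourier decay on sets of continued fractions}

Write $e(t)=e^{2\pi i t}$. The \textit{Fourier transform} of a Borel probability measure $\mu$ on $[0,1]$ is
$$\widehat\mu(\xi)=\int e(-\xi x)\,d\mu(x),\qquad \xi\in\R.$$
We say that $\mu$ \textit{decays with exponent} $\eta$ if $\widehat\mu(\xi)=O(|\xi|^{-\eta})$ as $|\xi|\to\infty$. The \textit{Fourier dimension} $\dim_F E$ of a Borel set $E$ is the supremum of those $2\eta\le 1$ for which some measure carried by $E$ decays with exponent $\eta$. It never exceeds the Hausdorff dimension $\dim E$, and $E$ is a \textit{Salem set} when the two agree.

Let $T(x)=1/x \bmod 1$ be the Gauss map. An \textit{alphabet} is a set $\cA\subset\N^m$ with at least two elements, which we call \textit{letters}. We write $B(\cA)$ for the irrationals in $[0,1]$ whose continued fraction expansion is a concatenation of letters. The main case is $m=1$, and the sets $B_N=B(\{1,\dots,N\})$ exhaust the badly approximable numbers. For a word $\a$, let $I_\a$ be its continued fraction interval and $q_\a$ its continuant. Gibbs measures on $B(\cA)$ are defined in Section \ref{sec:gibbs}. For infinite $\cA$ one needs a tail condition: for some $\delta>0$,
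\begin{equation}\label{tail}
\sum_{a\in\cA:\ q_a>K}\mu(I_a)=O(K^{-\delta}),\qquad K\to\infty .
\end{equation}

Kaufman \cite{Kaufman} constructed measures with polynomial decay on $B_N$ for $N\ge3$, and Queff\'elec and Ramar\'e \cite{QR} reached $N=2$. Jordan and Sahlsten \cite{JS} showed that the phenomenon belongs to the dynamics.

\begin{theorem}[Jordan--Sahlsten]\label{thm:JS}
A Gibbs measure for the Gauss map which satisfies \eqref{tail} and has dimension $s>1/2$ decays with some exponent $\eta>0$.
\end{theorem}

The qualitative side of this result is now well understood. Following the sum-product method of Bourgain and Dyatlov \cite{BD}, the restriction $s>1/2$ was removed for large classes of nonlinear systems by Sahlsten and Stevens \cite{SS}, by Algom, Rodriguez Hertz and Wang \cite{ARW}, and by Leclerc, Paukkonen and Sahlsten \cite{LPS}, who allow countably many branches. These papers do not give a value for the exponent.

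Much less is known about the rate. The two benchmarks are
\begin{equation}\label{old}
\frac{s(2s-1)}{(2s+1)(4-s)}\qquad\text{and}\qquad\frac{s(2s-1)}{(2s+1)(3-s)} .
\end{equation}
The first comes from \cite{QR} and is the limit of the method of \cite{JS}. The second was obtained recently by Lequen and Sahlsten \cite{LS}, who adapted the same method to Patterson--Sullivan measures of Schottky groups. At $s=1$ these numbers are $1/9$ and $1/6$. For Minkowski's question mark function, Alkauskas \cite{Alk} obtained the exponent $0.0472$.

\subsection{A faster rate}

Our exponent is expressed through the \textit{$L^p$ dimensions} of $\mu$. For $1<p\le2$ put
$$D_p=\sup\Big\{D\in[0,1]:\ \sum_{\a\in\cA^*}\mu(I_\a)^p\,q_\a^{2(p-1)D}<\infty\Big\},$$
where $\cA^*$ is the set of finite words in the letters of $\cA$. The number $D_2$ is the \textit{correlation dimension}. We call a Gibbs measure \textit{Lipschitz} if its potential, read through the inverse branches, is uniformly Lipschitz (Definition \ref{def:gibbs}). Bernoulli measures are Lipschitz, and so is the Hausdorff measure on $B(\cA)$ for finite $\cA$.

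\begin{theorem}\label{thm:main}
Let $\mu$ be a Gibbs measure on $B(\cA)$, let $1<p\le2$, and suppose that $D_p>1/2$. Put
$$\eta_p=\frac25\Big(1-\frac1p\Big)(2D_p-1),\qquad\text{so that}\qquad \eta_2=\frac{2D_2-1}{5}.$$
\begin{itemize}
\item[(1)] If $\mu$ is Lipschitz and \eqref{tail} holds for every $\delta$, as it does for finite $\cA$, then $\mu$ decays with every exponent $\eta<\eta_p$.
\item[(2)] If \eqref{tail} holds for some $\delta>0$, then $\mu$ decays with every exponent
$$\eta<\gamma\cdot\frac{\delta}{\delta+C_0}\cdot\eta_p .$$
Here $C_0$ is an absolute constant, and $\gamma\in(0,1]$ is any regularity index of $\mu$ in the sense of Definition \ref{def:gamma}. For Lipschitz measures one can take $\gamma=1$.
\end{itemize}
\end{theorem}

Under the hypotheses of Theorem \ref{thm:JS} a regularity index exists, and $D_p>1/2$ for $p$ close to $1$ (Lemma \ref{lma:tail}). So Theorem \ref{thm:main} contains Theorem \ref{thm:JS}. For Hausdorff measures it takes the following form.

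\begin{corollary}\label{cor:hausdorff}
Let $\cA$ be finite and $s=\dim B(\cA)>1/2$. Then the normalised $s$-dimensional Hausdorff measure on $B(\cA)$ decays with every exponent $\eta<(2s-1)/5$. In particular, the set of badly approximable numbers has Fourier dimension at least $2/5$.
\end{corollary}

Both numbers in \eqref{old} are at most $(2s-1)/6$, so this exponent is larger for every $s>1/2$. For $B_2$, where $s=0.5312\ldots$, they equal $0.0046\ldots$ and $0.0065\ldots$, against $0.0125\ldots$ here. For the question mark function, the setting of Salem's problem, the known exponent is almost tripled.

\begin{corollary}\label{cor:minkowski}
The Stieltjes measure of Minkowski's question mark function decays with exponent $0.137$.
\end{corollary}

\subsection{An obstruction to the optimal rate}

Energy integrals show that a measure with $D_2<1$ cannot decay with an exponent above $D_2/2$, and square root cancellation predicts this value. It is conjectured in \cite{Alk} for the question mark function. For Hausdorff measures it would make the sets $B(\cA)$ Salem, and so would settle the question, recorded in \cite{JS}, of whether the badly approximable numbers are Salem. Our second theorem shows that the prediction is false for general alphabets.

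\begin{theorem}\label{thm:theta}
Every Borel probability measure $\nu$ carried by $B(\cA)$ satisfies
\begin{equation}\label{squares}
\limsup_{n\to\infty}\ n^{1/2}\,|\widehat\nu(n^2/2)|>0,
\end{equation}
and hence $\dim_F B(\cA)\le 1/2$, in each of the following cases.
\begin{itemize}
\item[(1)] $\cA$ is any set of even digits. For example, $B(\{2,4,\dots,12\})$ has dimension greater than $1/2$ and is not a Salem set.
\item[(2)] $\cA\subset\N^m$ is a suitable finite alphabet with $\dim B(\cA)>s$, where $s<1$ is given in advance and $m$ depends on $s$.
\end{itemize}
\end{theorem}

Part (1) applies to Gibbs measures covered by Theorem \ref{thm:JS}. Part (2) limits what any theorem with a hypothesis on the dimension alone can achieve. Let $\eta^*(s)$ be the supremum of the exponents with which the Hausdorff measure on $B(\cA)$ decays for \textit{every} finite alphabet with $\dim B(\cA)\ge s$. Corollary \ref{cor:hausdorff} and Theorem \ref{thm:theta} give
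\begin{equation}\label{sandwich}
\frac{2s-1}{5}\le\eta^*(s)\le\frac14\qquad\text{for }\ \frac12<s<1 .
\end{equation}
As $s\to1$ the uniform exponent therefore lies between $1/5$ and $1/4$, rather than tending to $1/2$. We do not determine its exact value.

Other obstructions to the Salem property are known for badly approximable vectors (Hambrook and Yu \cite{HY}) and for Patterson--Sullivan measures with cusps (Fraser \cite{Fraser}). The one here is arithmetic and comes from the frequencies $n^2/2$.

Several ingredients of the proofs are borrowed. The reduction to oscillatory integrals over inverse branches is Kaufman's, and the use of mirrored words is from \cite{QR,JS}. Stopping at a given size of the continuant appears in \cite{BD,LS,Alk}. Linearising the phase on small boxes, applying a large sieve and counting resonances is the scheme of Bombieri and Iwaniec \cite{BI}. Renormalising theta sums along a continued fraction goes back to Hardy and Littlewood \cite{HL}. Theorem \ref{thm:theta} is close in spirit to the reciprocity obstructions which Rickards and Stange \cite{RS} found for denominators in continued fraction semigroups.

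Sections \ref{sec:cf} and \ref{sec:gibbs} collect what we need on continued fractions and Gibbs measures. Section \ref{sec:sieve} contains the large sieve inequality. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}, and Theorem \ref{thm:theta} in Section \ref{sec:theta}, which is independent of Sections \ref{sec:gibbs}--\ref{sec:proof}. Section \ref{sec:prospects} discusses what remains open.

\section{Continued fractions and continuants}\label{sec:cf}

For a digit $a\in\N$ let $T_a(x)=1/(x+a)$. For a word of digits $\a=(a_1,\dots,a_n)$ put $T_\a=T_{a_1}\circ\dots\circ T_{a_n}$ and $I_\a=T_\a([0,1])$. Let $q=q_\a$ and $q'=q'_\a$ be the denominators of $[a_1,\dots,a_n]$ and $[a_1,\dots,a_{n-1}]$, and put $v_\a=(q,q')$. The empty word has $v_\a=(1,0)$. The following facts are classical \cite{Khinchin}:
\begin{gather}
T_\a(x)=T_\a(0)+\frac{(-1)^n x}{q(q+q'x)},\qquad |T_\a'(x)|=\frac1{(q+q'x)^2},\qquad \frac1{2q^2}\le|I_\a|\le\frac1{q^2},\label{branch}\\
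q_\a q_\b\le q_{\a\b}\le 2q_\a q_\b,\qquad q_\a\ge 2^{(n-1)/2}.\label{mult}
\end{gather}
The \textit{mirror image} $\a^\leftarrow=(a_n,\dots,a_1)$ has the same continuant as $\a$, and $q'/q=[a_n,\dots,a_1]$. Hence a vector $v$ equals $v_\a$ for at most two words $\a$, and
\begin{equation}\label{mirror}
q'_\a/q_\a\in I_{\c^\leftarrow}\qquad\text{for every suffix $\c$ of $\a$.}
\end{equation}

\begin{lemma}\label{lma:separation}
Let $\cC$ be a family of words with $q_\c^2\le R$, none of which is a prefix of another. Then an interval of length $\ell$ meets $O(1+R\ell)$ of the intervals $I_\c$, $\c\in\cC$.
\end{lemma}

\begin{proof}
These intervals have disjoint interiors and lengths at least $1/(2R)$.
\end{proof}

\begin{lemma}\label{lma:lattice}
Let $x\in I_\b$ be irrational, where the digits of $\b$ are at most $K$. Let $1\le H<q_\b$ and $A\ge1$. A set of points $(r_1,r_2)\in\Z^2$ on which $r_1$ varies by at most $AH$, and $r_2-xr_1$ by at most $A/H$, has $O(KA^2)$ elements.
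\end{lemma}

\begin{proof}
Suppose that $1\le|r_1|\le H$, and let $q_j\le|r_1|<q_{j+1}$ be consecutive denominators of convergents of $x$. Then $q_{j+1}\le q_\b$, so $q_{j+1}\le(K+1)q_j$. By the best approximation property,
\begin{equation}\label{bad}
|r_2-xr_1|\ge\frac1{q_j+q_{j+1}}\ge\frac1{(K+2)|r_1|}.
\end{equation}
So in the coordinates $(r_1,r_2-xr_1)$, a box with sides $H$ and $1/(2(K+2)H)$ holds at most one integer point. The given set is covered by $O(KA^2)$ such boxes.
\end{proof}

\section{Gibbs measures}\label{sec:gibbs}

In Sections \ref{sec:gibbs} and \ref{sec:proof}, words, prefixes and suffixes consist of whole letters of $\cA$.

\begin{definition}[Gibbs measures]\label{def:gibbs}
A probability measure $\mu$ on $B(\cA)$ is a \textit{Gibbs measure} if there are weights $w_a:B(\cA)\to(0,\infty)$, $a\in\cA$, and constants $C$ and $\kappa\in(0,1)$ with the following properties. For all bounded Borel functions $f$,
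$$\int f\,d\mu=\sum_{a\in\cA}\int w_a(x)f(T_a x)\,d\mu(x),$$
and $|\log w_a(x)-\log w_a(y)|\le C\kappa^k$ whenever $x$ and $y$ share their first $k\ge0$ letters. The measure is \textit{Lipschitz} if moreover $|\log w_a(x)-\log w_a(y)|\le C|x-y|$ for all $a,x,y$.
\end{definition}

Thus $\mu$ is fixed by the dual transfer operator of the locally H\"older potential $\varphi$ given by $\varphi\circ T_a=\log w_a$. After the usual normalisation of the potential, this includes the invariant Gibbs measures of \cite{JS}; see also \cite{MU}. We do not require invariance.

For $\a=a_1\cdots a_n\in\cA^n$ put $w_\a(x)=\prod_j w_{a_j}(T_{a_{j+1}\cdots a_n}x)$. Summing geometric series shows that the functions $\log w_\a$ obey the bounds of Definition \ref{def:gibbs} with a constant independent of $\a$. Since $\mu(I_\a)=\int w_\a\,d\mu$, it follows that
\begin{equation}\label{qb}
w_\a(x)\asymp\mu(I_\a),\qquad\mu(I_{\a\b})\asymp\mu(I_\a)\mu(I_\b).
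\end{equation}

\begin{definition}[Regularity index]\label{def:gamma}
A number $\gamma\in(0,1]$ is a \textit{regularity index} of $\mu$ if $\mu$ is Lipschitz, or if
$$\sum_{k\ge0}\kappa^k\sum_{\c\in\cA^k}\mu(I_\c)^{1-\gamma}<\infty .$$
\end{definition}

\begin{lemma}\label{lma:tail}
If \eqref{tail} holds, then $\mu$ has a regularity index. If in addition $m=1$ and $\mu$ is invariant, then $\liminf_{p\downarrow1}D_p\ge\dim\mu$.
\end{lemma}

\begin{proof}
There are $O(K^2)$ letters with $q_a\le K$. By \eqref{tail} and H\"older's inequality on dyadic ranges of $q_a$, there is $\gamma_0\in(0,1)$ with $\sum_a\mu(I_a)^{1-\gamma_0}q_a^{2\gamma_0}<\infty$. The sum $Z_k(\gamma)=\sum_{\c\in\cA^k}\mu(I_\c)^{1-\gamma}$ is log-convex in $\gamma$. Also $Z_k(0)=1$, and $Z_k(\gamma_0)\le C^k$ by \eqref{qb}. Hence $Z_k(\gamma)\le C^{k\gamma/\gamma_0}$ for $\gamma\le\gamma_0$, and every small $\gamma$ is a regularity index.

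For the second claim let $0\le D<\dim\mu=h_\mu/\lambda_\mu$, the ratio of the entropy and the Lyapunov exponent. The pressure $Q(t)=P(\varphi+t(\varphi+D\log|T'|))$ is finite for $|t|<\gamma_0$. It is therefore analytic there, with $Q(0)=0$ and $Q'(0)=-h_\mu+D\lambda_\mu<0$; see \cite{MU} or \cite[Section 3]{JS}. So $Q(t)<0$ for small $t>0$. For such $t$ the series defining $D_{1+t}$ converges at $D$.
\end{proof}

\section{A large sieve inequality for continuants}\label{sec:sieve}

We use the large sieve in the following form. If $\sigma$ is a finite complex measure on $\R^d/\Z^d$, $d\in\{1,2\}$, and $H\ge1$, then
\begin{equation}\label{ls}
\sum_{n\in\Z^d,\ |n|\le H}\Big|\int e(n\cdot\theta)\,d\sigma(\theta)\Big|^2\ll H^d\,(|\sigma|\times|\sigma|)\{\|\theta-\theta'\|\le1/H\}.
\end{equation}
Here $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to $\Z^d$. To prove \eqref{ls}, take a Schwartz function $W\ge\mathbf 1_{[-1,1]^d}$ with $\widehat W$ supported in $[-\frac14,\frac14]^d$. Insert the weight $W(n/H)$, expand the square and apply Poisson summation.

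Let $X\ge10$ and $\xi=X^{10}$. In view of \eqref{branch}, the phase we need is
$$\Phi(v,x)=\frac{\xi x}{q(q+q'x)},\qquad v=(q,q').$$
Let $\cV$ be a finite set of integer vectors with $q\ge X^3$ and $0\le q'\le q$. Let $\nu$ be a finite positive measure on $[0,1]$, and put
$$E(v)=\int e(\Phi(v,x))\,d\nu(x),\qquad \cE=(\nu\times\nu)\{|x-y|\le X^{-4}\}.$$

Tile the plane by half-open squares $S$ of side $X$, and the line by half-open intervals $J$ of length $X^{-2}$. Keep only the squares which meet $\cV$ and the intervals of positive $\nu$ measure. Choose points $v_S=(q_S,q_S')\in S\cap\cV$ and $x_J\in J\cap[0,1]$, and define
$$g_{S,J}=\nabla_v\Phi(v_S,x_J)\in\R^2,\qquad k(S,J)=\Big\lfloor\frac{4X^8}{(q_S+q_S'x_J)^2}\Big\rfloor\in[0,4X^2].$$

\begin{definition}[Resonances]
Given an interval $J$ and an integer $k$, a pair $(S,J')$ is a \textit{resonance} for $(J,k)$ if
$$k(S,J)=k\qquad\text{and}\qquad\|g_{S,J}-g_{S,J'}\|\le1/X.$$
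We write $\Delta$ for the largest number of resonances for a single $(J,k)$.
\end{definition}

\begin{proposition}\label{prop:sieve}
With an absolute implied constant,
$$\sum_{v\in\cV}|E(v)|^2\ll X^4\,\Delta\,\cE .$$
\end{proposition}

\begin{proof}
Fix $S$ and $J$, and write $v=v_S+Xs$ and $x=x_J+X^{-2}t$ with $s\in[-2,2]^2$ and $t\in[-2,2]$. In this range $q\asymp q_S$ and $q+q'x\asymp q_S$. As $\Phi$ is homogeneous of degree $-2$ in $v$, we get
$$\partial_s^\alpha\partial_t^j\Phi\ll_{\alpha,j}\xi\, q_S^{-2-|\alpha|}X^{|\alpha|-2j}\le X^{4-2|\alpha|-2j},$$
where $|\alpha|$ is the order of $\alpha$. So all derivatives of order at least two are bounded. At the origin $\partial_t\Phi=X^8/(q_S+q_S'x_J)^2$. Taylor's formula now gives
$$\Phi(v,x)=\Phi(v_S,x_J)+g_{S,J}\cdot(v-v_S)+\tfrac14k(S,J)\,t+R_{S,J}(s,t),$$
where $R_{S,J}$ and each of its derivatives are bounded uniformly in $S$, $J$ and $X$.

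Multiply $e(R_{S,J})$ by a fixed smooth cutoff which equals $1$ on $[-1,1]^3$ and is supported in $(-2,2)^3$. Expanding in a Fourier series, we have on $[-1,1]^3$
$$e(R_{S,J}(s,t))=\sum_{n\in\Z^2,\,l\in\Z}c^{S,J}_{n,l}\,e\Big(\frac{n\cdot s+lt}4\Big),\qquad|c^{S,J}_{n,l}|\ll(1+|n|+|l|)^{-4}.$$
Put $F_J(k)=\int_J e(kt/4)\,d\nu(x)$. For $v\in S$ we obtain
$$E(v)=\sum_{n,l}e\Big(\frac{n\cdot s}4\Big)\sum_J c^{S,J}_{n,l}\,e(\Phi(v_S,x_J))\,F_J(k(S,J)+l)\,e(g_{S,J}\cdot(v-v_S)).$$

Fix $(n,l)$ and apply \eqref{ls}, with $d=2$ and $H=X$, to the inner sum on each square. Let $N(S,J)$ be the number of $J'$ with $\|g_{S,J}-g_{S,J'}\|\le1/X$. Using $2|ab|\le|a|^2+|b|^2$, we find that the squared $\ell^2(\cV)$ norm of the $(n,l)$ term is at most a constant times $(1+|n|+|l|)^{-8}$ times
$$X^2\sum_{S,J}N(S,J)\,|F_J(k(S,J)+l)|^2\le X^2\Delta\sum_J\ \sum_{0\le k\le4X^2}|F_J(k+l)|^2 .$$
By \eqref{ls} with $d=1$ and $H=4X^2$, the last double sum is $O(X^2\cE)$. Minkowski's inequality in $(n,l)$ finishes the proof.
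\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Overview}

Write $\xi=X^{10}$. The argument has four steps.
\begin{itemize}
\item[(1)] We expand $\mu$ along \textit{outer} words with $q_\a$ close to $X^3$, and separate the weight $w_\a(x)$ from the oscillation. What remains depends on $x$ at the scale $X^{-4}$, that is, on an \textit{inner} word with continuant close to $X^2$.
\item[(2)] We sort the outer and inner words into a few classes, on each of which the relevant subwords have nearly constant measure.
\item[(3)] We count resonances. The nearest integer vector to $g_{S,J}-g_{S,J'}$ is almost determined by rough information on the direction of $v_S$ and the position of $J'$. In turn it determines both of them much more precisely.
\item[(4)] We interpolate between Proposition \ref{prop:sieve} and the trivial bound.
\end{itemize}

\subsection{Fixing parameters and separating the weights}

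Fix $D$ with $1/2<D<D_p$, and put $\eta_0=\frac25(1-\frac1p)(2D-1)$. By conjugation we may assume that $\xi=X^{10}$ is large and positive.

For $R\ge1$ let $\cW(R)$ be the set of words $\a\in\cA^*$ with $q_\a^2\ge R$ of which no proper prefix has this property. Every point of $B(\cA)$ begins with exactly one of these words, and they have $O(1+\log R)$ letters by \eqref{mult}. Hence
\begin{equation}\label{expand}
\overline{\widehat\mu(\xi)}=\sum_{\a\in\cW(X^6)}\int w_\a(x)\,e(\xi T_\a x)\,d\mu(x).
\end{equation}
For a Borel set $G\subset[0,1]$ define
$$\Sigma(G)=\sum_{\a\in\cW(X^6)}\mu(I_\a)\Big|\int_G e(\xi T_\a x)\,d\mu(x)\Big|,\qquad\Sigma^*=\sup_G\Sigma(G).$$
Note that $\Sigma(G)\le\mu(G)$.

\begin{lemma}\label{lma:weights}
If $\gamma$ is a regularity index of $\mu$, then $|\widehat\mu(\xi)|\ll(\Sigma^*)^\gamma$.
\end{lemma}

\begin{proof}
Put $f_\a=w_\a/\mu(I_\a)$. These functions are uniformly bounded by \eqref{qb}. If $\mu$ is Lipschitz, they extend to uniformly Lipschitz functions on $[0,1]$. Inserting $f_\a(x)=f_\a(0)+\int_0^1f_\a'(y)\mathbf 1_{y<x}\,dy$ in \eqref{expand} gives
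$$|\widehat\mu(\xi)|\ll\Sigma([0,1])+\int_0^1\Sigma((y,1])\,dy\le2\Sigma^*.$$

In the general case choose a point $x_\c\in I_\c\cap B(\cA)$ for each $\c\in\cA^*$. For $x\in B(\cA)$, write $f_\a(x)$ as the telescoping series of the values $f_\a(x_\c)$ along the prefixes $\c$ of $x$. The $k$th term is $O(\kappa^k)$ and depends only on $\a$ and the first $k$ letters of $x$. Therefore
$$|\widehat\mu(\xi)|\ll\sum_{k\ge0}\kappa^k\sum_{\c\in\cA^k}\Sigma(I_\c)\le(\Sigma^*)^\gamma\sum_{k\ge0}\kappa^k\sum_{\c\in\cA^k}\mu(I_\c)^{1-\gamma}.\qedhere$$
\end{proof}

Let $\eps>0$ be the reciprocal of a large integer, and let $1\le K\le\xi$ be a parameter. We write $A\les B$ if $A\ll(K\xi^\eps)^CB$ with an \textit{absolute} constant $C$. The constant in $\ll$ may depend on $\mu$, $p$, $D$, $\delta$ and $\eps$, but not on $\xi$, $K$ or $G$. We write $A\approx B$ if $A\les B\les A$.

\begin{proposition}\label{prop:main}
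There is an absolute constant $C_0$ such that
$$\Sigma^*\ll K^{-\delta}\log\xi+(K\xi^\eps)^{C_0}\xi^{-\eta_0}.$$
\end{proposition}

Theorem \ref{thm:main}(2) follows from this and Lemma \ref{lma:weights}: take $K=\xi^{\eta_0/(\delta+C_0)}$, then $\eps$ small and $D$ close to $D_p$. Part (1) follows by taking $\delta$ large. We now fix $G$ and bound $\Sigma(G)$.

\subsection{Decomposition into uniform classes}

Call the words of $\cW(X^6)$ \textit{outer} and those of $\cW(X^4)$ \textit{inner}. Remove from $\Sigma(G)$ the outer words which contain a letter with $q_a>K$, and remove from $G$ the intervals of the inner words which contain such a letter. By \eqref{tail} and \eqref{qb} the error is $O(K^{-\delta}\log\xi)$.

The remaining words have digits at most $K$. By \eqref{mult}, the outer ones have $q^2\approx X^6$ and the inner ones have $q^2\approx X^4$. So there are $\les X^6$ of them, and we may also remove those whose interval has measure below $\xi^{-2}$, at a cost $\les\xi^{-1}$.

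\begin{construction}[Factorisation at scale $h$]
Let $\cH=\{X^{-2j\eps/3}:j=0,1,\dots,1/\eps\}$. For $h\in\cH$ put
$$M=Xh^{3/2}\in[1,X].$$
Factor an outer word as $\a=\c_4\c_3\c_2\c_1$, where $\c_1$, $\c_2\c_1$ and $\c_3\c_2\c_1$ are its shortest suffixes with $q^2$ at least $M$, $M^2$ and $X^2$ respectively. Factor an inner word as $\b=\c_5\c_6\c_7$, where $\c_5$ and $\c_5\c_6$ are its shortest prefixes with $q^2$ at least $1/h$ and $M/h$ respectively. Factors may be empty.
\end{construction}

By \eqref{mult} we have $q_{\c_i}^2\approx R_i$, where
$$(R_1,\dots,R_7)=\big(M,\ M,\ X^2/M^2,\ X^4,\ 1/h,\ M,\ X^4h/M\big).$$
In particular
\begin{equation}\label{product}
R_2R_4R_5R_7=X^8\qquad\text{for every }h\in\cH .
\end{equation}

The \textit{type} of an outer or inner word is the list of the integers $\lfloor\log_2\mu(I_{\c_i})\rfloor$, taken over all its factors at all scales $h\in\cH$. By \eqref{qb} each factor has measure $\gg\xi^{-2}$, so there are $(\log\xi)^{O(1/\eps)}\les1$ types. Let $\cU$ be the set of remaining outer words of one type, and $\cU'$ the set of remaining inner words of one type. Let $\nu$ be the restriction of $\mu$ to $G\cap\bigcup_{\b\in\cU'}I_\b$, which we may assume is nonzero. By \eqref{branch}, and since $\nu$ is real, $|\int e(\xi T_\a x)\,d\nu|=|E(v_\a)|$. So Proposition \ref{prop:main} reduces to the bound
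\begin{equation}\label{goal}
\Sigma':=\sum_{\a\in\cU}\mu(I_\a)\,|E(v_\a)|\les\xi^{-\eta_0}.
\end{equation}

For $h\in\cH$, let $N_i=N_i(h)$ be the number of distinct factors $\c_i$ which occur in $\cU$ or $\cU'$. Their intervals all have measure comparable to one number $\rho_i=\rho_i(h)$. The factors have $O(\log\xi)$ letters, and the words of any one length have total measure $1$. Together with $D<D_p$ this gives
\begin{equation}\label{counts}
N_i\rho_i\les1\qquad\text{and}\qquad N_i\rho_i^p\les R_i^{-(p-1)D}.
\end{equation}

\subsection{Counting resonances}

We apply Section \ref{sec:sieve} to $\nu$ and $\cV=\{v_\a:\a\in\cU\}$. For each square $S$ fix $\a_S\in\cU$ with $v_{\a_S}=v_S$. Choose each $x_J$ in $B(\cA)\cap I_{\b_J}$ for some $\b_J\in\cU'$.

\begin{proposition}\label{prop:resonance}
We have $\Delta\les\max_{h\in\cH}N_1(h)N_3(h)N_6(h)$.
\end{proposition}

\begin{proof}
Fix $J$ and $k$, and write $x=x_J$. To a resonance $(S,J')$ with $v_S=(q,q')$ we attach the numbers
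$$y=x_{J'},\qquad \omega=q'/q,\qquad u=q+q'x,\qquad u'=q+q'y,$$
$$\beta=\frac{\xi}{u^3},\qquad\sigma=\frac{q'}u=\frac{\omega}{1+\omega x},\qquad\tau=\frac{(y-x)u}{u'}=\frac{y-x}{1+\sigma(y-x)}.$$
Here $u/u'=1-\sigma\tau\in[\frac12,2]$, and $\omega\mapsto\sigma$ is bi-Lipschitz on $[0,1]$. Also $\tau$ has the sign and the order of magnitude of $y-x$, and
\begin{equation}\label{tau}
\partial\tau/\partial y=(u/u')^2\asymp1,\qquad\partial\tau/\partial\sigma=-\tau^2 .
\end{equation}

We have $u\approx X^3$, and the condition $k(S,J)=k$ confines $u^{-2}$ to an interval of length $X^{-8}$. So $u$ lies in a fixed interval of length $\les X$, and $|\beta-\beta_0|\les1/X$ for a fixed number $\beta_0\approx X$.

Since $\Phi(v,y)-\Phi(v,x)=\xi(y-x)/(uu')$, differentiation in $v$ gives
$$(g_1,g_2):=g_{S,J}-g_{S,J'}=\frac{\xi(y-x)}{uu'}\Big(\frac{(1,x)}{u}+\frac{(1,y)}{u'}\Big).$$
That is, $g_1=\beta(2\tau-\sigma\tau^2)$ and $g_2-xg_1=\beta\tau^2$. Let $r=(r_1,r_2)$ be the integer vector within $1/X$ of $(g_1,g_2)$. Then
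\begin{equation}\label{res}
|r_1-\beta_0(2\tau-\sigma\tau^2)|\les1/X,\qquad|r_2-xr_1-\beta_0\tau^2|\les1/X .
\end{equation}

Assign to the resonance the smallest $h\in\cH$ with $|y-x|\le h$. Then either $|y-x|\approx h$, or $h=X^{-2/3}$ and $M=1$. It is enough to show that $\les N_1N_3N_6$ resonances are assigned a given $h$. We do this by making four successive choices, using the factorisations at scale $h$.

\smallskip
\textit{Step 1: the rough position.} Choose the sign of $y-x$, the factor $\c_1$ of $\a_S$, and the factors $\c_5,\c_6$ of $\b_{J'}$. As $|y-x|\le h$, Lemma \ref{lma:separation} leaves $\les1$ possibilities for $\c_5$. So there are $\les N_1N_6$ choices in all. After this choice $\omega$ lies in an interval of length $1/M$ by \eqref{mirror}, and $y$ lies in an interval of length $h/M$.

\smallskip
\textit{Step 2: the vector $r$.} By \eqref{tau}, $\tau$ now varies by $O(h/M)$. Also $|\tau|\le2h$. By \eqref{res}, the variations of $r_1$ and of $r_2-xr_1$ are respectively
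$$\les\frac{Xh}{M}=h^{-1/2}\qquad\text{and}\qquad\les\frac{Xh^2}{M}+\frac1X\le2h^{1/2}.$$
Apply Lemma \ref{lma:lattice} with $H=h^{-1/2}\le X^{1/3}<q_{\b_J}$. It leaves $\les1$ choices for $r$.

\smallskip
\textit{Step 3: the square $S$.} We claim that $\omega$ is now confined to an interval of length $\les M^{-2}$. This is trivial if $M=1$, so suppose that $|y-x|\approx h$. By the second inequality in \eqref{res}, $\tau^2$ varies by $\les X^{-2}$. The sign of $\tau$ is fixed, so $\tau$ varies by $\les X^{-2}h^{-1}$. By the first inequality, $\sigma\tau^2$ varies by $\les X^{-2}h^{-1}$ as well. Hence $\sigma$, and with it $\omega$, varies by $\les X^{-2}h^{-3}=M^{-2}$, as claimed.

None of the words $\c_2\c_1$ that occur in $\cU$ is a suffix of another. So \eqref{mirror} and Lemma \ref{lma:separation}, applied to their mirror images, leave $\les1$ choices for $\c_2\c_1$. There are at most $N_3$ choices for $\c_3$, and then $\omega$ lies in an interval of length $X^{-2}$. Since
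$$v_S=\frac{u}{1+\omega x}\,(1,\omega),$$
with $u\approx X^3$ in an interval of length $\les X$, the vector $v_S$ lies in a ball of radius $\les X$. Altogether there are $\les N_3$ choices for $S$.

\smallskip
\textit{Step 4: the interval $J'$.} Now $\sigma$ is fixed, and $\partial_\tau(2\tau-\sigma\tau^2)=2u/u'\ge1$. By \eqref{tau} and \eqref{res}, $y$ is confined to an interval of length $\les X^{-2}$. This leaves $\les1$ choices for $J'$.
\end{proof}

\subsection{Completion of the proof of the main theorem}

Fix the scale $h$ which attains the maximum in Proposition \ref{prop:resonance}, and put $\Pi=\prod_{i=1}^7N_i\rho_i$. We have $|\cU|\le N_1N_2N_3N_4$ and $|\cU'|\le N_5N_6N_7$. By \eqref{qb}, $\mu(I_\a)\asymp\rho_1\rho_2\rho_3\rho_4$ on $\cU$ and $\mu(I_\b)\asymp\rho_5\rho_6\rho_7$ on $\cU'$. The trivial bound is therefore
\begin{equation}\label{trivial}
\Sigma'\ll\Pi .
\end{equation}

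Two points at distance at most $X^{-4}$ lie in nearby intervals $I_\b$, and by Lemma \ref{lma:separation} each $I_\b$, $\b\in\cU'$, is within $X^{-4}$ of $\les1$ others. So $\cE\les N_5N_6N_7(\rho_5\rho_6\rho_7)^2$. Each vector of $\cV$ comes from at most two words. The Cauchy--Schwarz inequality and Propositions \ref{prop:sieve} and \ref{prop:resonance} now give
\begin{equation}\label{bilinear}
\Sigma'\les\rho_1\rho_2\rho_3\rho_4\,\big(N_1N_2N_3N_4\cdot X^4\cdot N_1N_3N_6\cdot\cE\big)^{1/2}\les\frac{X^2\,\Pi}{(N_2N_4N_5N_7)^{1/2}} .
\end{equation}

Let $1/p'=1-1/p$, so that $0<2/p'\le1$. Take the geometric mean of \eqref{trivial} and \eqref{bilinear}, with weight $2/p'$ on the latter. By \eqref{counts} and \eqref{product},
$$\Sigma'\les X^{4/p'}\prod_{i\in\{1,3,6\}}N_i\rho_i\prod_{i\in\{2,4,5,7\}}(N_i\rho_i^p)^{1/p}\les X^{4/p'}X^{-8D/p'}=\xi^{-\eta_0}.$$
This is \eqref{goal}. Proposition \ref{prop:main} and Theorem \ref{thm:main} are proved.\qed

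\subsection{Hausdorff measure and the question mark function}

\begin{proof}[Proof of Corollary \ref{cor:hausdorff}]
The $s$-dimensional Hausdorff measure of $B(\cA)$ is positive and finite \cite{MU}. Its normalisation $\mu$ is a Lipschitz Gibbs measure with $w_a=|T_a'|^s$. Thus $\mu(I_\a)\asymp q_\a^{-2s}$, and the series defining $D_2$ is comparable to $\sum_\a\mu(I_\a)q_\a^{-2(s-D)}$. This converges exactly when $D<s$, so $D_2=s$ and Theorem \ref{thm:main}(1) applies. The last assertion follows from Jarn\'ik's theorem \cite{Jarnik} that $\dim B_N\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minkowski}]
Here $\cA=\N$ and $w_a=2^{-a}$, so Theorem \ref{thm:main}(1) applies. Let $Y_k(t)$ be the sum of $q_\a^t$ over the words with digit sum $k$. The series defining $D_2$ is $\sum_k4^{-k}Y_k(2D)$.

For $k\ge1$, each word with digit sum $k+1$ arises in exactly one way from a word with digit sum $k$, by raising the last digit by one or by appending a $1$. These operations send $(q,q')$ to $(q+q',q')$ and to $(q+q',q)$. So the sum of $q+q'$ is tripled at each step. The sums $U$ of $q^2+q'^2$ and $V$ of $qq'$ become $3U+4V$ and $U+2V$. Hence $Y_k(1)\ll3^k$ and $Y_k(2)\ll\Lambda^k$, where $\Lambda=(5+\sqrt{17})/2$. By H\"older's inequality,
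$$Y_k(1.686)\ll\big(3^{0.314}\Lambda^{0.686}\big)^k,\qquad0.314\log3+0.686\log\Lambda<1.3861<\log4 .$$
Thus $2D_2\ge1.686$ and $\eta_2\ge0.1372$.
\end{proof}

\section{The theta obstruction}\label{sec:theta}

\subsection{Theta functions and continued fractions}

In this section words are words of digits. For $\Im z>0$ let
$$\vartheta(z)=\sum_{n\in\Z}e^{\pi in^2z},\qquad\vartheta_4(z)=\vartheta(z+1),\qquad\vartheta_2(z)=\sum_{n\in\Z}e^{\pi i(n+1/2)^2z}.$$
Let $\Theta$ be the column vector with entries $\vartheta,\vartheta_4,\vartheta_2$, and let $\zeta=e^{i\pi/4}$. All square roots are principal. We use the classical identities \cite{Mumford}
$$\vartheta(z+2)=\vartheta(z),\qquad\vartheta_2(z+1)=\zeta\vartheta_2(z),\qquad\Theta(-\bar z)=\overline{\Theta(z)},$$
$$(\vartheta,\vartheta_4,\vartheta_2)(-1/z)=(-iz)^{1/2}\,(\vartheta,\vartheta_2,\vartheta_4)(z).$$

The link with Fourier decay is the function
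$$F(x,t)=\Re\big(e^{-i\pi/8}e^{-t/4}\vartheta(x+ie^{-t})\big).$$

\begin{lemma}\label{lma:link}
If \eqref{squares} fails for $\nu$, then $\int F(x,t)\,d\nu(x)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We have $\int\vartheta(x+iy)\,d\nu(x)=\sum_n\overline{\widehat\nu(n^2/2)}\,e^{-\pi n^2y}$. If $\widehat\nu(n^2/2)=o(n^{-1/2})$, this is $o(y^{-1/4})$ as $y\to0$.
\end{proof}

Extend $T_a$ to an isometry of the upper half-plane by $G_a(z)=1/(\bar z+a)$. The identities above give
\begin{equation}\label{onestep}
(\vartheta,\vartheta_4,\vartheta_2)(G_az)=\zeta\,\overline{(z+a)^{1/2}\,(\vartheta,\vartheta_2,\vartheta_4)(z+a)} .
\end{equation}
Hence $\Theta(G_az)=U_a\overline{(z+a)^{1/2}\Theta(z)}$, where $U_a$ lies in the finite group of monomial matrices whose nonzero entries are eighth roots of unity.

For a word $\a$ of length $n$ put $G_\a=G_{a_1}\circ\dots\circ G_{a_n}$, $U_\a=U_{a_1}\overline{U_{a_2}}U_{a_3}\cdots$ and $j_\a(z)=q_\a+q'_\a z$. For even $n$ the map $G_\a$ is the M\"obius map $T_\a$. We have $j_{\a\b}(z)=j_\a(T_\b z)j_\b(z)$. The same identity holds for the square roots, since these are holomorphic off $(-\infty,0]$ and positive on $(0,\infty)$. Induction gives
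\begin{equation}\label{cocycle}
\Theta(G_\a z)=\begin{cases}U_\a\, j_\a(z)^{1/2}\,\Theta(z),&n\text{ even},\\[2pt] U_\a\,\overline{j_\a(z)^{1/2}\,\Theta(z)},&n\text{ odd}.\end{cases}
\end{equation}
For even $a$ the first row of $U_a$ is $(\zeta,0,0)$. So if all digits of $\a$ are even, the first row of $U_\a$ is $(1,0,0)$ for even $n$ and $(\zeta,0,0)$ for odd $n$. Thus the roots of unity do not accumulate, and this is the source of the obstruction.

\subsection{Even digits}

\begin{proposition}\label{prop:positive}
If $x\in B(2\N)$, then $F(x,t)\ge1/5$ for every $t\in\R$.
\end{proposition}

\begin{proof}
Let $x=[a_1,a_2,\dots]$ and $y=e^{-t}$. Put $z_0=x+iy$ and $z_k=G_{a_k}^{-1}z_{k-1}=1/\bar z_{k-1}-a_k$. With $\a=(a_1,\dots,a_k)$ we have
\begin{equation}\label{height}
y=\Im z_k/|j_\a(z_k)|^2 .
\end{equation}
If $|z_k|<1$, then $|j_\a(z_k)|\ge q_\a-q_\a'\ge q_\a/2$, so \eqref{height} rules this out for large $k$. Let $n\ge0$ be the first index with $|z_n|\ge1$.

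We claim that $\Im z_n\ge\sqrt3/2$. For $n=0$ this follows from $0<x<1/2$, so let $n\ge1$. The point $z_k$ lies on the geodesic $L_k$ joining $-b_k$ to $x_k=T^kx\in(0,\frac12)$, where $b_0=\infty$ and $b_k=a_k+1/b_{k-1}\ge2$. This geodesic crosses the unit circle at a single point $w_k$. Its real part is $x$ for $k=0$, and otherwise
$$\Re w_k=\frac{b_kx_k-1}{b_k-x_k}\in\Big[-\frac12,\frac12\Big].$$
So $\Im w_k\ge\sqrt3/2$. The point $w'=G_{a_n}^{-1}w_{n-1}=w_{n-1}-a_n$ of $L_n$ has the same height as $w_{n-1}$. Since $|z_{n-1}|<1$, the point $z_n$ lies between $w'$ and $x_n$ on $L_n$. Since $|z_n|\ge1$, it lies between $w'$ and $w_n$. As $L_n$ is a semicircle, the claim follows.

Consequently $|\vartheta(z_n)-1|\le2\sum_{k\ge1}e^{-\pi k^2\sqrt3/2}<0.132$, so $|\vartheta(z_n)|>0.868$ and $|\arg\vartheta(z_n)|<0.133$. Now apply \eqref{cocycle} with $\a=(a_1,\dots,a_n)$. By \eqref{height},
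$$y^{1/4}|\vartheta(z_0)|=(\Im z_n)^{1/4}|\vartheta(z_n)|>0.83 .$$
The argument of $j_\a(z_n)^{1/2}$ lies in $[0,\pi/2)$. So, up to an error of $0.133$, the argument of $\vartheta(z_0)$ lies in $[0,\pi/2]$ for even $n$ and in $[-\pi/4,\pi/4]$ for odd $n$. In both cases it is within $3\pi/8+0.133$ of $\pi/8$. The cosine of $3\pi/8+0.133$ exceeds $0.25$, so $F(x,t)>0.83\cdot0.25>1/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(1)]
Lemma \ref{lma:link} and Proposition \ref{prop:positive} give \eqref{squares}. Decay with an exponent above $1/4$ would contradict \eqref{squares}, so $\dim_FB(\cA)\le1/2$. For $\cA=\{2,4,\dots,12\}$ we have $|T_a'|\ge(a+\frac12)^{-2}$ on $[0,\frac12]$, and $\sum_{a\in\cA}(a+\frac12)^{-1}>1.06$. Hence $\dim B(\cA)>1/2$.
\end{proof}

\subsection{Dimension close to one}

Say that a word $\a$ has \textit{sign} $\chi(\a)=\pm1$ if it has even length and the first row of $U_\a$ is $(\pm1,0,0)$. Signs multiply under concatenation. We need three kinds of auxiliary words.

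\begin{itemize}
\item[(a)] The word $\mathbf e_k=(2,\dots,2)$ of length $2k$ has sign $+1$.
\item[(b)] The matrices $U_\a$ of words of even length form a finite semigroup of invertible matrices, hence a group. So there is a finite list of words such that each word $\g$ of even length has $U_{\g\mathbf t}=I$ for some $\mathbf t$ of even length in the list.
\item[(c)] There is a word $\mathbf s$ of sign $-1$. Indeed, some word $(1,1,\dots,1)$ of positive even length has $U=I$. By \eqref{onestep}, the first row of $U_1$ is $(0,\zeta,0)$ and the second row of $U_b$ is $(0,0,\zeta^{1-b})$. So changing the second digit from $1$ to $5$ reverses the first row of the product.
\end{itemize}

Given $s\in(0,1)$, fix $N$ so large that $\dim B_N>s$ and that all these words have digits at most $N$. From now on all words have digits at most $N$, and implied constants depend only on $N$ and the auxiliary words $\mathbf s$, $\mathbf t$. Put $x_*=[2,2,\dots]$ and
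$$\Psi(x,L)=\int_0^LF(x,t)\,dt,\qquad\ell_\a=2\log q_\a,\qquad\psi(\a)=\Psi(T_\a x_*,\ell_\a).$$

\begin{lemma}\label{lma:additive}
The function $F$ is bounded on $B_N\times[0,\infty)$. There is a constant $C_1$ such that for every word $\a$ with a sign, every $x\in B_N$ and every $L\ge0$,
\begin{equation}\label{additive}
|\Psi(T_\a x,\ell_\a+L)-\psi(\a)-\chi(\a)\Psi(x,L)|\le C_1 .
\end{equation}
In particular $\psi(\a\b)=\psi(\a)+\chi(\a)\psi(\b)+O(1)$.
\end{lemma}

\begin{proof}
The function $(\Im z)^{1/4}\|\Theta(z)\|$, with the Euclidean norm, is continuous and $\mathrm{SL}_2(\Z)$ invariant. Let $x\in B_N$ and $0<y\le1$. By \eqref{bad}, the image of $x+iy$ under a matrix with bottom row $(c,d)$, $c\ne0$, has height
$$\frac{y}{(cx+d)^2+c^2y^2}\le\frac1{2|c|\,|cx+d|}\le\frac{N+2}2 .$$
So these points $x+iy$ project to a compact part of the modular surface. Together with Cauchy's estimate, this gives
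\begin{equation}\label{HL}
|\vartheta(z)|\ll y^{-1/4},\qquad|\vartheta'(z)|\ll y^{-5/4}
\end{equation}
for all $z$ within a bounded hyperbolic distance of $x+iy$. In particular $F$ is bounded.

Since $|T_\a x-T_\a x_*|\le e^{-\ell_\a}$, the second bound in \eqref{HL} gives $|F(T_\a x,t)-F(T_\a x_*,t)|\ll e^{t-\ell_\a}$ for $0\le t\le\ell_\a$. Hence
\begin{equation}\label{head}
\Psi(T_\a x,\ell_\a)=\psi(\a)+O(1).
\end{equation}

Next let $t\ge0$, $y=e^{-t}$ and $j=j_\a(x)\in[q_\a,2q_\a]$. Then
$$T_\a(x+iy)=T_\a x+\frac{iy}{j\,j_\a(x+iy)},\qquad j_\a(x+iy)=j+iyq_\a'=j(1+O(y)).$$
So $T_\a(x+iy)$ is within hyperbolic distance $O(y)$ of $T_\a x+iy/j^2$. By \eqref{cocycle} and \eqref{HL},
$$F(T_\a x,t+2\log j)=\chi(\a)F(x,t)+O(e^{-t}).$$
Integrate over $t\in[0,L]$ and add \eqref{head}. As $2\log j=\ell_\a+O(1)$ and $F$ is bounded, we obtain \eqref{additive}. For the last claim take $x=T_\b x_*$ and $L=\ell_\b$, and use $\ell_{\a\b}=\ell_\a+\ell_\b+O(1)$.
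\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(2)]
Let $n$ be large. For $\g\in\{1,\dots,N\}^{2n}$ choose $\mathbf t$ as in (b). The words $\g\mathbf t$ and $\mathbf s\g\mathbf t\mathbf s$ both have sign $+1$, and by Lemma \ref{lma:additive}
$$\psi(\mathbf s\g\mathbf t\mathbf s)=-\psi(\g\mathbf t)+O(1).$$
So one of the two, say $\tilde\g$, has $\psi(\tilde\g)\ge-O(1)$. By Proposition \ref{prop:positive}, $\psi(\mathbf e_k)\ge\ell_{\mathbf e_k}/5\ge k/2$. Hence there is $k_0$, independent of $n$ and $\g$, such that
$$\psi(\mathbf e_k\tilde\g)\ge C_1+1\qquad\text{for all }k\ge k_0 .$$
The words $\tilde\g$ have even lengths $2n+O(1)$. We can therefore choose $k=k(\g)\in[k_0,k_0+O(1)]$ so that all the words $\mathbf e_{k}\tilde\g$ have the same length $m$. Let $\cA\subset\N^m$ be the set of these words. Each has sign $+1$.

Let $x\in B(\cA)$ have letters $a_1,a_2,\dots$. Applying \eqref{additive} $r$ times gives
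$$\Psi(x,\ell_{a_1}+\dots+\ell_{a_r})\ge r .$$
As $\cA$ is finite and $F$ is bounded, there are $c,C>0$ with $\Psi(x,L)\ge cL-C$ for all $x\in B(\cA)$ and $L\ge0$. If \eqref{squares} failed for a measure $\nu$ on $B(\cA)$, Lemma \ref{lma:link} would give $\int\Psi(x,L)\,d\nu(x)=o(L)$, which is a contradiction.

It remains to estimate the dimension. The map $\g\mapsto\mathbf e_k\tilde\g$ is $O(1)$-to-one, and by \eqref{mult} it multiplies the continuant by $O(1)$. Hence
$$\sum_{a\in\cA}(2q_a)^{-2s}\gg\sum_{\g\in\{1,\dots,N\}^{2n}}q_\g^{-2s}.$$
Since $s<\dim B_N$, the right side tends to infinity with $n$ by Bowen's formula \cite{MU}. For large $n$ the left side thus exceeds $1$. As $|T_a'|\ge(2q_a)^{-2}$, this gives $\dim B(\cA)>s$.
\end{proof}

\section{Prospects}\label{sec:prospects}

\subsection{Between $1/5$ and $1/4$}

We expect that the upper bound in \eqref{sandwich} is the truth, and that $\dim_FB(\cA)=\min\{\dim B(\cA),1/2\}$ for finite sets $\cA$ of even digits. We have not proved this. Proposition \ref{prop:sieve} counts resonances in absolute value, and passing $1/5$ by this route would require cancellation between them.

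The same two numbers occur for a cusp form of weight $k$. The Rankin--Selberg method bounds its $n$th coefficient by $O(n^{k/2-1/5})$ for any subgroup of finite index in $\mathrm{SL}_2(\Z)$. The exponent $k/2-1/4+\eps$ comes from Weil's bound for Kloosterman sums, which is available for congruence subgroups; see \cite{Selberg}.

Theorem \ref{thm:main} also gives nothing in dimension at most $1/2$. There polynomial decay is known from the works cited in the introduction, but no comparable exponent is.

\subsection{Alphabets without the obstruction}

Theorem \ref{thm:theta} uses alphabets on which the multiplier of $\vartheta$ is trivial. It does not apply to the sets $B_N$ or to the question mark function. So the Salem property of the badly approximable numbers and the conjecture of \cite{Alk} remain open. The theorem does show that neither can follow from an argument which uses only the Gibbs property and the dimension.

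\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures, arXiv:2306.01275.

\bibitem{Alk} G. Alkauskas, The Minkowski $?(x)$ function and Salem's problem. II, arXiv:2609.39181.

\bibitem{BI} E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$, \textit{Ann. Scuola Norm. Sup. Pisa} 13 (1986), 449--472.

\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic surfaces, \textit{Geom. Funct. Anal.} 27 (2017), 744--771.

\bibitem{Fraser} J. M. Fraser, Quantitative flatness and obstructions in Fourier analysis, arXiv:2606.13170.

\bibitem{HY} K. Hambrook and H. Yu, Non-Salem sets in metric Diophantine approximation, \textit{Int. Math. Res. Not.} (2023).

\bibitem{HL} G. H. Hardy and J. E. Littlewood, Some problems of Diophantine approximation. II, \textit{Acta Math.} 37 (1914), 193--239.

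\bibitem{Jarnik} V. Jarn\'ik, Zur metrischen Theorie der diophantischen Approximationen, \textit{Prace Mat.-Fiz.} 36 (1928--29), 91--106.

\bibitem{JS} T. Jordan and T. Sahlsten, Fourier transforms of Gibbs measures for the Gauss map, \textit{Math. Ann.} 364 (2016), 983--1023.

\bibitem{Kaufman} R. Kaufman, Continued fractions and Fourier transforms, \textit{Mathematika} 27 (1980), 262--267.

\bibitem{Khinchin} A. Ya. Khinchin, \textit{Continued Fractions}, Dover, 1997.

\bibitem{LPS} G. Leclerc, S. Paukkonen and T. Sahlsten, Fourier decay in parabolic $C^{1+\alpha}$ systems with overlaps, arXiv:2505.15468.

\bibitem{LS} F. Lequen and T. Sahlsten, Quantitative Fourier decay for Patterson--Sullivan measures of dimension larger than $1/2$, arXiv:2607.18010.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \textit{Graph Directed Markov Systems}, Cambridge University Press, 2003.

\bibitem{Mumford} D. Mumford, \textit{Tata Lectures on Theta I}, Birkh\"auser, 1983.

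\bibitem{QR} M. Queff\'elec and O. Ramar\'e, Analyse de Fourier des fractions continues \`a quotients restreints, \textit{Enseign. Math.} 49 (2003), 335--356.

\bibitem{RS} J. Rickards and K. E. Stange, Reciprocity obstructions in semigroup orbits in $\mathrm{SL}(2,\Z)$, arXiv:2401.01860.

\bibitem{SS} T. Sahlsten and C. Stevens, Fourier transform and expanding maps on Cantor sets, arXiv:2009.01703.

\bibitem{Selberg} A. Selberg, On the estimation of Fourier coefficients of modular forms, \textit{Proc. Sympos. Pure Math.} 8 (1965), 1--15.

\end{thebibliography}

\end{document}
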